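\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\pa{\partial}\def\e{\varepsilon}\def\tr{\operatorname{tr}}
\def\bu{\mathbf u}\def\bv{\mathbf v}\def\bU{\mathbf U}\def\ba{\mathbf a}
\def\bb{\mathbf b}\def\bc{\mathbf c}\def\bd{\mathbf d}\def\be{\mathbf e}
\def\bff{\mathbf f}\def\bg{\mathbf g}\def\bh{\mathbf h}\def\bq{\mathbf q}
\def\bR{\mathbf R}\def\bF{\mathbf F}\def\bn{\bar\nabla}
\def\cB{\mathcal B}\def\cF{\mathcal F}\def\cH{\mathcal H}\def\cK{\mathcal K}
\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cP{\mathcal P}\def\cR{\mathcal R}
\def\cS{\mathcal S}\def\cV{\mathcal V}\def\cX{\mathcal X}\def\cY{\mathcal Y}
\def\sA{\mathsf A}\def\sB{\mathsf B}\def\sC{\mathsf C}

\begin{document}

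\title[Steady Prandtl Layer with Secondary Flow]{Steady Three-Dimensional Prandtl Layer with Secondary Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In classes of finite regularity, the three-dimensional Prandtl equations have so far been solved only when the secondary flow is absent, small, or decoupled by a symmetry. We prove local-in-$x$ well-posedness of the steady equations for large data of finite regularity under two open conditions: the tangential velocity turns monotonically across the layer, and the skin-friction lines bend towards lower pressure. When these lines bend the other way, the linearized problem loses infinitely many derivatives. The proof turns the quotient and the pseudo entropy used by Guo and Wang for compressible layers into a vector and a matrix.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
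Let $\Gamma=[0,L]\times\mathbb T$. In the domain $(x,y,z)\in\Omega_L=\Gamma\times[0,\infty)$ we consider the steady three-dimensional Prandtl equations
\begin{equation}\label{P}
\begin{cases}
\bu\cdot\nabla\bu+w\bu_z+\nabla p=\bu_{zz},\qquad \nabla\cdot\bu+w_z=0,\\
(\bu,w)|_{z=0}=0,\qquad \lim_{z\to\infty}\bu=\bU,\qquad \bu|_{x=0}=\bu_0 .
\end{cases}
\end{equation}
Here $\bu=(u,v)$ is the tangential velocity and $\nabla=(\pa_x,\pa_y)$. The normal velocity is always $w=w[\bu]:=-\int_0^z\nabla\cdot\bu\,dz'$. We write $\ba^\perp=(-a_2,a_1)$ and $\ba\wedge\bb=\ba^\perp\cdot\bb$.

\smallskip
\noindent{$\bullet$ \it The outer flow:} We fix a smooth $\bU=(U,V)$ on $[0,L_0]\times\mathbb T$ with $U>0$ and $\bU\cdot\nabla\bU+\nabla p=0$, and we always take $L\le L_0$. We also fix a smooth solution $\delta>0$ of $\nabla\cdot(\delta\bU)=0$; its value at $x=0$ may be chosen freely. Put
\[
\zeta=\frac z{\delta(x,y)},\quad \varpi=\frac{\zeta}{1+\zeta},\quad
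|f|_n=\|e^{\zeta}f\|_{C^n_b},\quad [\bu]_n=1+|\bu-\bU|_n .
\]
The $C^n_b$ norm is taken in the coordinates $(x,y,\zeta)$, or in $(y,\zeta)$ for initial data. For $n=\infty$, finiteness means finiteness for every integer $n$.

\smallskip
\noindent{$\bullet$ \it Secondary flow:} A layer has secondary flow when the direction of $\bu$ depends on $z$. This is the main obstacle in the well-posedness problem for the three-dimensional equations, which is one of the open problems listed by Oleinik and Samokhin \cite{OS}. We study layers in which the direction turns monotonically. Since $\bu\wedge\bu_z=u^2\pa_z(v/u)$, we express this by
\begin{equation}\label{H}
u\ge c_0\varpi,\qquad \bu\wedge\bu_z\ge c_0\varpi^2e^{-\zeta},\qquad c_0>0 .
\end{equation}
Neither $u$ nor $v$ has to be monotone in $z$.

\smallskip
\noindent{$\bullet$ \it The wall condition:} Let $\tau=\bu_z|_{z=0}$ be the wall shear. Our second assumption is
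\begin{equation}\label{W}
-\tau\wedge\pa_z^4\bu\,|_{z=0}\ge c_0 .
\end{equation}
A solution satisfies $\bu_{zz}=\nabla p$ and $\tau\wedge\pa_z^4\bu=2\tau\wedge(\tau\cdot\nabla\tau)$ at the wall. Thus \eqref{H} gives $\tau\wedge\nabla p>0$, and \eqref{W} says that the integral curves of $\tau$, the skin-friction lines, bend towards the side of lower pressure. Layers that turn in the opposite sense are covered by the reflection $(y,v)\mapsto(-y,-v)$.

\subsection{Well-posedness of the three-dimensional layer}
The compatibility conditions below are necessary for regularity at $x=z=0$, and they involve only the Taylor series of $\bu_0$ at the wall; see Section \ref{seccomp}. The numbers of derivatives are not optimized.

\begin{theorem}\label{thm1}
Let $20\le n\le\infty$ and $J=n+32$. Let $\bu_0$ satisfy $[\bu_0]_{5J}<\infty$, the compatibility conditions of order $J$, and \eqref{H}--\eqref{W}. There is $L>0$, depending only on $c_0$, $[\bu_0]_{260}$, $\bU$ and $\delta$, such that \eqref{P} has a solution on $\Omega_L$ with $[\bu]_n<\infty$. It satisfies \eqref{H}--\eqref{W} with $c_0/4$ in place of $c_0$. It is unique among all solutions with $[\bu]_{20}<\infty$.
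\end{theorem}

The dependence on the data is Lipschitz, on any interval on which the two conditions hold.

\begin{theorem}\label{thm2}
Let $20\le n<\infty$, $J=n+32$, and let $L\le L_0$ be arbitrary. Let $\hat\bu$ be a solution on $\Omega_L$, with data $\hat\bu_0$, which satisfies \eqref{H}--\eqref{W} and $[\hat\bu]_{5J}\le C_0$. There are $\e_1,C>0$, depending only on $n,L,c_0,C_0,\bU,\delta$, with the following property. If $\bu_0$ is compatible of order $J$ and $|\bu_0-\hat\bu_0|_{5J}\le\e_1$, then \eqref{P} has a solution on the whole of $\Omega_L$, unique in the same class as above, and
\[
|\bu-\hat\bu|_n\le C|\bu_0-\hat\bu_0|_{5J}.
\]
\end{theorem}

\begin{remark}
No smallness, symmetry, or Gevrey regularity is assumed in Theorem \ref{thm1}. Up to reflection, data as in the theorem exist for every outer flow whose streamlines have nonzero curvature along $x=0$; see Remark \ref{data}. The hypotheses do exclude a vanishing pressure gradient, and also Gaussian tails as $z\to\infty$.
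\end{remark}

\subsection{Vector quotient and matrix pseudo entropy}
Let $P=\bu\cdot\nabla+w\pa_z-\pa_z^2$. The linearization of \eqref{P} is
\begin{equation}\label{L}
\cL_\bu\ba:=P\ba+\ba\cdot\nabla\bu+b\,\bu_z=\bff,\qquad b=w[\ba].
\end{equation}
The equation for $\nabla\ba$ contains $\nabla b\otimes\bu_z$, which has one tangential derivative too many.

Guo and Wang \cite{GW1} meet such a term in the temperature equation of the two-dimensional compressible layer. They control the velocity through the quotient $q$ of Guo and Iyer \cite{GI}, the ratio of the normal to the tangential velocity. They then absorb the bad term into the pseudo entropy $\pa_x^k\Theta+\pa_x^{k-1}q\,\Theta_y$, where $\Theta$ is the temperature and $y$ their normal variable. We use this idea with $\bu$ itself in the role of $\Theta$.

The scalar quotient $b/u$ does not suffice, because there are two tangential directions. Under \eqref{H}, however, $\bu$ and $\bu_z$ are linearly independent for $z>0$. We can therefore define a \emph{vector quotient} $\bq$ and a \emph{matrix pseudo entropy} $S$ by
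\begin{equation}\label{qS}
b=\bu\cdot\bq,\qquad b_z=\bu_z\cdot\bq,\qquad S=\nabla\ba+\bq\otimes\bu_z .
\end{equation}
Then $\tr S=0$, and $\bq_z=\gamma\bu^\perp$ for a scalar $\gamma$. Only one combination of tangential derivatives of $\bq$ survives in the equation for $S$, namely $\nabla\wedge\bq$. The trace of the same equation expresses this combination through terms without such derivatives. Hence $(\ba,S,\gamma)$ solves a closed system with no loss.

The system is singular at $z=0$, where $\bu\wedge\bu_z$ vanishes to second order. Moreover, $\gamma$ obeys a dynamic boundary condition
\[
\lambda^{-1}\tau\cdot\nabla\gamma=\gamma_z+\cdots\quad\text{on }z=0,\qquad
\lambda=-\frac{\tau\wedge\pa_z^4\bu}{2\,\tau\wedge\pa_z^2\bu}\Big|_{z=0}.
\]
The singular term has a good sign for a suitable symmetrizer. The boundary condition contributes a multiple of $\gamma^2/\lambda$ to the energy, and this is where \eqref{W} enters. We pass to the nonlinear problem by a Nash--Moser iteration.

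\subsection{Ill-posedness when the wall condition is reversed}
Let $\cX_N$ and $\cY_N$ be the spaces of vector fields with finite norm $|\cdot|_N$ whose derivatives of order at most $N$ vanish at $x=0$, and which satisfy
\[
\ba=\ba_{zz}=\ba_{zzz}=0\quad(\ba\in\cX_N),\qquad \bff=\bff_z=0\quad(\bff\in\cY_N)\qquad\text{on }z=0 .
\]
Under \eqref{H}--\eqref{W} we shall prove $|\ba|_0\le C|\cL_\bu\ba|_{13}$ on $\cX_\infty$. Monotone turning alone does not give any estimate of this kind.

\begin{theorem}\label{thm3}
Let $\bu$ solve \eqref{P} on $\Omega_L$ with $[\bu]_\infty<\infty$. Suppose that
\[
\tau_1>0,\qquad\tau\wedge\pa_z^2\bu>0,\qquad\tau\wedge\pa_z^4\bu>0
\]
at some point $(L,y_0,0)$. Then there are no $n$ and $C$ such that $|\ba|_0\le C|\cL_\bu\ba|_n$ for all $\ba\in\cX_\infty$.
\end{theorem}

The perturbations in the proof oscillate across the skin-friction lines with a frequency $k\gg1$, and grow along them at a rate of order $k^{1/4}$. Remark \ref{rev} gives solutions of this type that satisfy \eqref{H}.

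\subsection{Literature review}
In two dimensions, the steady problem was solved by Oleinik with the von Mises transformation \cite{OS}. Higher regularity is due to Guo--Iyer \cite{GI} and Wang--Zhang \cite{WZ}. Guo--Wang introduced the pseudo entropy in their work on compressible layers \cite{GW2,GW1}. It is a relative of Alinhac's good unknown \cite{Al}.

For unsteady two-dimensional flows, Oleinik's theorem for monotone data was recovered by energy methods in Alexandre--Wang--Xu--Yang \cite{AWXY} and Masmoudi--Wong \cite{MW}. Our $\gamma$ is an analogue of the unknown of \cite{AWXY}, with $v/u$ in place of the velocity, and the use of a Nash--Moser scheme also follows that paper. Without monotonicity, G\'erard-Varet--Dormy \cite{GD} found an instability of rate $k^{1/2}$ at an interior critical point. The instability in Theorem \ref{thm3} is generated at the wall.

For unsteady three-dimensional flows, well-posedness holds for analytic data \cite{SC} and in the Gevrey class $2$ \cite{LMY}. Liu--Wang--Yang obtained classical solutions without secondary flow \cite{LWY1}, and proved linear ill-posedness around shear flows with secondary flow \cite{LWY2}. In the steady problem, by contrast, our estimate relies on the secondary flow.

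The closest earlier work is that of Shen--Wang--Yang \cite{SWY}. They study the steady three-dimensional equations with a constant outer flow, for small $W^{2,\infty}$ perturbations of a rotated monotone two-dimensional layer, by means of maximum principles. Guo--Li--Ma--Zhang \cite{GLMZ} construct axisymmetric layers with swirl, for which the system splits into the two-dimensional one and a linear equation. To our knowledge, Theorem \ref{thm1} is the first existence theorem in finite regularity that allows a large secondary flow with no symmetry. It requires $\nabla p\neq0$, so it does not contain the result of \cite{SWY}.

\smallskip
\noindent{\it Organization of the paper:} Section \ref{sec2} solves the linearized problem. Section \ref{sec3} treats the compatibility conditions and proves Theorems \ref{thm1} and \ref{thm2}. Theorem \ref{thm3} is proved in Section \ref{sec4}. Throughout, $\chi$ is a smooth cut-off equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and $\|\cdot\|$ is the norm of $L^2(\mathbb R_+,d\zeta)$. A function is \emph{flat} if it vanishes to infinite order at $x=0$. Constants may depend on $L$, $\bU$ and $\delta$.

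\section{Existence for the Linearized Prandtl Layer}\label{sec2}
\subsection{Setting and an abstract estimate}
Let $\bn$ be the tangential gradient at fixed $\zeta$, so that $\nabla=\bn-\zeta(\nabla\log\delta)\pa_\zeta$. The chain rule gives
\[
\cB(\ba,\bb):=\ba\cdot\nabla\bb+w[\ba]\bb_z=\ba\cdot\bn\bb+W[\ba]\bb_\zeta,\qquad
W[\ba]:=-\frac1\delta\int_0^\zeta\bn\cdot(\delta\ba)\,d\zeta' .
\]
By the choice of $\delta$, the coefficient $W[\bu]=W[\bu-\bU]$ is bounded. Interpolation in $C^n_b$ yields
\begin{equation}\label{B}
|\cB(\ba,\bb)|_n\le C_n\big(|\ba|_{n+1}|\bb|_1+|\ba|_1|\bb|_{n+1}\big).
\end{equation}
If $\ba$ and $\bb$ vanish at the wall, then $\cB(\ba,\bb)$ vanishes there to second order. The residual
\[
\bR=\cR(\bu):=\cB(\bu,\bu)-\bu_{zz}+\nabla p
\]
satisfies $|\bR|_n\le C_n[\bu]_1[\bu]_{n+2}$, by the equation for $\bU$. Also $\cR(\bu+\ba)=\cR(\bu)+\cL_\bu\ba+\cB(\ba,\ba)$.

In this section $\bu$ need not be a solution. Put $m=\bu\wedge\bu_z$ and, with all derivatives evaluated at $z=0$,
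\[
m_0=\tau\wedge\bu_{zz},\qquad \kappa=-\tau\wedge\pa_z^4\bu,\qquad
\lambda=\frac{\kappa}{2m_0},\qquad \mu=\frac{\tau\wedge\bR_{zz}}{\kappa}.
\]
We call $\bu$ \emph{admissible} if $\bu=\bu_{zzz}=0$ at the wall, \eqref{H}--\eqref{W} hold on $\Omega_L$, and $|\mu|\le10^{-3}$. In that case $m=\frac12m_0z^2+O(z^3)$, $\bR_z|_{z=0}=0$, and $\tau_1,m_0,\lambda$ have positive lower bounds. Among fields that vanish at the wall, $u/\varpi$, $e^\zeta m/\varpi^2$, $\kappa$ and $\mu$ depend continuously in the supremum norm on $\bu$ in the norm $|\cdot|_4$.

\begin{proposition}\label{lin}
Let $\bu$ be admissible with $[\bu]_\infty<\infty$, and let $r=13$. Then $\cL_\bu:\cX_\infty\to\cY_\infty$ is bijective, and $\bff=\cL_\bu\ba$ implies
\begin{equation}\label{tame}
|\ba|_n\le C_n\big(|\bff|_{n+r}+[\bu]_{n+r}|\bff|_r\big),\qquad n\ge0 .
\end{equation}
The constant depends on $\bu$ only through $c_0$ and an upper bound for $[\bu]_r$.
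\end{proposition}

All constants in this section have this dependence. We set $Y_n=|\bff|_{n+7}+[\bu]_{n+7}|\bff|_7$. By interpolation,
\begin{equation}\label{Y}
[\bu]_{j+7}\,Y_n\le C\,Y_{n+j}.
\end{equation}

The next lemma is the standard energy method for symmetric systems, with unknowns in a Hilbert space.

\begin{lemma}\label{abs}
Let $\cV$ be a separable real Hilbert space, and let $\|\cdot\|_\cH\le C\|\cdot\|_\cV$ be a second norm. Let $\mathsf m_1,\mathsf m_2,\mathsf a$ be bilinear forms depending smoothly on $(x,y)\in\Gamma$. Assume that the $\mathsf m_i$ are symmetric and bounded for $\|\cdot\|_\cH$, that $\mathsf a$ is bounded on $\cV$, and that for some $c>0$
\[
\mathsf m_1(Z,Z)\ge c\|Z\|_\cH^2,\qquad \mathsf a(Z,Z)\ge c\|Z\|_\cV^2-c^{-1}\|Z\|_\cH^2 .
\]
Let $\Theta_n$ be $1$ plus the $C^n(\Gamma)$ norms of the three forms, in the respective spaces of bounded forms. For each flat $\mathsf g\in C^\infty(\Gamma;\cV')$ there is a unique flat $Z\in C^\infty(\Gamma;\cV)$ with
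\begin{equation}\label{weak}
\mathsf m_1(\pa_xZ,Z')+\mathsf m_2(\pa_yZ,Z')+\mathsf a(Z,Z')=\mathsf g(Z')\qquad\text{for all }Z'\in\cV .
\end{equation}
Moreover, $\|Z\|_{C^n(\Gamma;\cV)}\le C(n,c,\Theta_1)\big(\|\mathsf g\|_{C^{n+2}}+\Theta_{n+3}\|\mathsf g\|_{C^0}\big)$.
\end{lemma}

\begin{proof}
1. Let $Z$ be a flat smooth solution. Apply $\pa^\alpha_{x,y}$ with $|\alpha|=n$, take $Z'=\pa^\alpha Z$, and integrate in $y$. By symmetry, the principal terms give $\frac12\frac d{dx}\int\mathsf m_1(\pa^\alpha Z,\pa^\alpha Z)\,dy$, up to an error bounded by $C\Theta_1\sum_{|\beta|=n}\int\|\pa^\beta Z\|_\cH^2dy$. The same bound covers the terms in which exactly one derivative falls on $\mathsf m_i$. Every other commutator pairs $\pa^\alpha Z$ with a derivative of $Z$ of order $n-j$, $j\ge1$, through a form of norm at most $C\Theta_{j+1}$. The inequalities of Young and Gronwall give
\[
\|Z\|_{H^n(\Gamma;\cV)}\le C\Big(\|\mathsf g\|_{C^n}+\sum_{j=1}^n\Theta_{j+1}\|Z\|_{H^{n-j}(\Gamma;\cV)}\Big).
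\]
By induction and interpolation, $\|Z\|_{H^n(\Gamma;\cV)}\le C(\|\mathsf g\|_{C^n}+\Theta_{n+1}\|\mathsf g\|_{C^0})$. This proves uniqueness, and Sobolev embedding gives the stated bound.

2. On a finite-dimensional subspace of $\cV$, \eqref{weak} is a linear symmetric hyperbolic system, so it has a flat smooth solution. The bounds of Step 1 do not depend on the subspace. A weak limit along an increasing sequence of subspaces with dense union solves \eqref{weak}.
\end{proof}

By splitting the integral near $\zeta=0$ we have, for every $\eta>0$,
\begin{equation}\label{low}
\|f\|\le\eta\|f\|_{H^1}+C_\eta\|\sqrt\varpi f\| .
\end{equation}
Put $P_0=\delta^2\bu\cdot\bn-\pa_\zeta^2$, so that $\delta^2P=P_0+\delta^2W[\bu]\pa_\zeta$. In view of \eqref{low}, Lemma \ref{abs} applies with $\cV=H^1_0(\mathbb R_+)$ and $\|\cdot\|_\cH=\|\sqrt\varpi\,\cdot\|$ to every Dirichlet problem
\begin{equation}\label{dir}
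P_0X+D_1X_\zeta+D_2X=g,\qquad X|_{\zeta=0}=0,
\end{equation}
whose coefficient matrices $D_1,D_2$ are bounded together with their tangential derivatives.

\subsection{Reformulation}
We write $(\nabla\ba)_{ij}=\pa_ia_j$, $(\ba\otimes\bb)_{ij}=a_ib_j$, and
\[
A=\nabla\bu,\qquad \Pi=\tau^\perp\otimes\tau,\qquad \ell(X)=m_0^{-1}\tr\big((\nabla\tau)X\big).
\]
At the wall, $\bR_{zz}=2\tau\cdot\nabla\tau+w_{zz}\tau-\pa_z^4\bu$. Therefore
\begin{equation}\label{ell}
\ell(\Pi)=m_0^{-1}\,\tau\wedge(\tau\cdot\nabla\tau)=(\mu-1)\lambda .
\end{equation}

To construct solutions, we treat $\ba$, $S$ and $\gamma$ as independent unknowns and recover \eqref{qS} afterwards. We encode them in $Z=(\bh,T,G)$, which takes values in
\[
\cV=H^1_0(\mathbb R_+;\mathbb R^2)\times H^1_0(\mathbb R_+;\mathbb R^{2\times2})\times H^1(\mathbb R_+),\qquad
\|Z\|_\cH^2=\|\sqrt\varpi Z\|^2+|G(0)|^2 .
\]
Given $Z$, define
\begin{equation}\label{def}
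\begin{gathered}
\ba=e^{-\zeta/2}\bh,\qquad S=T+\lambda^{-1}G\,\Pi,\qquad\gamma=e^\zeta G,\qquad s=\lambda^{-1}G(0),\\
\bq=s\tau^\perp+\int_0^z\gamma\bu^\perp dz',\qquad b=\bu\cdot\bq,\qquad M=S-\bq\otimes\bu_z .
\end{gathered}
\end{equation}
Then $b_z=\bu_z\cdot\bq$, and $b$, $b_z$, $M$ vanish at the wall. The function $\hat\bq=e^{-\zeta}\bq$ solves $\hat\bq_\zeta+\hat\bq=\delta G\bu^\perp$, and $b_z=e^\zeta\bu_z\cdot\hat\bq$. Hardy's inequalities $\|f/\zeta\|\le2\|f_\zeta\|$ and $\|f/\zeta^2\|\le\|f_\zeta/\zeta\|$, valid when $f(0)=0$, then give
\begin{equation}\label{qb}
\|\hat\bq\|_{H^1}+\Big\|\frac{\hat\bq-s\tau^\perp}\zeta\Big\|+\Big\|\frac{b_z}\varpi\Big\|+\Big\|\frac b{\zeta^2}\Big\|\le C\big(\|G\|+|G(0)|\big).
\end{equation}
Next we set
\begin{align*}
H&=AM+MA+bA_z+\nabla w\otimes\ba_z+(\ba\cdot\nabla)A-\nabla\bff,\\
Q&=-(A\bq+\gamma\bu_z^\perp)\otimes\bu_z+\bq\otimes P\bu_z-2\gamma\,\bu^\perp\otimes\bu_{zz},\\
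K&=m^{-1}\tr(H-Q).
\end{align*}
None of these contains a tangential derivative of $Z$. The extended system is
\begin{equation}\label{ext}
\begin{cases}
P\ba+\ba\cdot\nabla\bu+b\bu_z=\bff,\\
PS=K\,\bu^\perp\otimes\bu_z+Q-H,\\
P\gamma=K_z,\qquad(\gamma_z+K)|_{z=0}=\nabla\cdot(s\tau).
\end{cases}
\end{equation}
The equations are understood in distributions on $z>0$. The third one shows that $\pa_z(\gamma_z+K)$ is square integrable near the wall, so the trace is well defined.

\begin{lemma}\label{equiv}
Let $\bff\in\cY_\infty$.

{\rm(i)} If a flat $Z\in C^\infty(\Gamma;\cV)$ solves \eqref{ext}, then $b=w[\ba]$, and hence $\cL_\bu\ba=\bff$.

{\rm(ii)} Every solution $\ba\in\cX_\infty$ of $\cL_\bu\ba=\bff$ is obtained in this way.
\end{lemma}

\begin{proof}
1. We first derive identities that use only $\bq_z=\gamma\bu^\perp$, $\bq|_{z=0}=s\tau^\perp$ and $b=\bu\cdot\bq$. Let
\[
\omega=\pa_xq_2-\pa_yq_1,\qquad\tilde K=\omega+w\gamma-\gamma_z .
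\]
We have $\bu\cdot\nabla\bq-\nabla b=\omega\bu^\perp-A\bq$ and $\bq_{zz}=\gamma_z\bu^\perp+\gamma\bu_z^\perp$. Hence $P\bq-\nabla b=\tilde K\bu^\perp-A\bq-\gamma\bu_z^\perp$, and the product rule gives
\begin{equation}\label{I1}
P(\bq\otimes\bu_z)-\nabla b\otimes\bu_z=\tilde K\,\bu^\perp\otimes\bu_z+Q .
\end{equation}
Furthermore, $\omega_z=\nabla\cdot(\gamma\bu)=\bu\cdot\nabla\gamma-w_z\gamma$ and $\omega|_{z=0}=\nabla\cdot(s\tau)$. Thus
\begin{equation}\label{I2}
P\gamma=\tilde K_z,\qquad(\gamma_z+\tilde K)|_{z=0}=\nabla\cdot(s\tau).
\end{equation}
Finally, with $E=M-\nabla\ba$, the gradient of $\eqref{ext}_1$ reads
\begin{equation}\label{I3}
P\nabla\ba+\nabla b\otimes\bu_z+H=AE+EA .
\end{equation}

2. We prove (i). Comparison of $\eqref{ext}_3$ with \eqref{I2} gives $K=\tilde K$. Subtracting \eqref{I1} and \eqref{I3} from $\eqref{ext}_2$, we obtain $PE+AE+EA=0$. Since $\tr(\bu^\perp\otimes\bu_z)=m$, the trace of $\eqref{ext}_2$ is $P(\tr S)=0$.

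By $\eqref{ext}_1$ and \eqref{qb} we have $\bh\in C^\infty(\Gamma;H^2)$. So $E$ and $\tr S$ are flat elements of $C^\infty(\Gamma;H^1_0)$, and both vanish by uniqueness for \eqref{dir}. It follows that $\nabla\cdot\ba=\tr M=-b_z$.

3. We prove (ii). Put $b=w[\ba]$, and define $\bq$ and $S$ by \eqref{qS}, that is,
\[
\bq=m^{-1}(b_z\bu^\perp-b\,\bu_z^\perp).
\]
As $b=O(z^2)$, the field $\bq$ is smooth up to the wall, and $\bq|_{z=0}=s\tau^\perp$ with $s=b_{zz}|_{z=0}/m_0$. From $\bu\cdot\bq_z=0$ we get $\bq_z=\gamma\bu^\perp$, with $z\gamma$ smooth. Differentiating $b_z=\bu_z\cdot\bq$ twice gives
\[
(m^2\gamma)_z=m\,(b_{zzz}-\bu_{zzz}\cdot\bq)=\tfrac12m_0\kappa s\,z^3+O(z^4),
\]
because $b_{zzz}=-\nabla\cdot\ba_{zz}=O(z^2)$ and $\bu_{zzz}|_{z=0}=0$. Hence $\gamma$ is smooth and $\gamma|_{z=0}=\lambda s$.

Define $Z$ from $(\ba,S,\gamma)$ by the first line of \eqref{def}. Since $S|_{z=0}=s\Pi$, we have $T|_{z=0}=0$. At infinity, $\bq$, $\gamma$ and their derivatives in $(x,y,\zeta)$ grow at most linearly. So $Z$ is a flat element of $C^\infty(\Gamma;\cV)$. Now $E=0$, and the sum of \eqref{I1} and \eqref{I3} is $\eqref{ext}_2$ with $\tilde K$ in place of $K$. Its trace gives $\tilde K=K$, because $\tr S=0$. Then \eqref{I2} is $\eqref{ext}_3$.
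\end{proof}

\subsection{Estimates on the quotient and the pseudo entropy}
We first isolate the singular part of \eqref{ext}. Put $\cK=\delta e^{-\zeta}K$, $\bd=(0,-\Pi/\lambda,1)$ and $\beta=1-\delta\,\nabla\cdot(\tau/\lambda)$.

\begin{lemma}\label{struct}
The system \eqref{ext} can be written as
\begin{equation}\label{sys}
P_0Z=\bd\,\cK_\zeta+\cF_1+\cF_f,\qquad
(G_\zeta+\cK)|_{\zeta=0}=\frac\delta\lambda\,\tau\cdot\nabla G(0)-\beta G(0),
\end{equation}
with $\cK=\cK_0+\cK_1+\cK_2+\cK_f$. At each $(x,y)$, the terms $\cK_0,\cK_1,\cK_2,\cF_1$ are linear functions of $Z(x,y)\in\cV$, and
\begin{gather}
\cK_0=\frac4\zeta\Big(\ell(T)+\mu\,\big(G-G(0)\big)\Big),\label{K0}\\
\|\cK_1\|\le C(\|Z\|+|G(0)|),\qquad\|\cK_2\|\le C\|\bh\|_{H^1},\qquad\|\cF_1\|\le C\|Z\|_\cV .\label{K1}
\end{gather}
As operators from $\cV$ to $L^2$, these four terms have $C^n(\Gamma)$ norms at most $C_n[\bu]_{n+6}$. The terms $\cK_f,\cF_f$ do not depend on $Z$. They are flat, and their norms in $C^n(\Gamma;L^2)$ are at most $C_nY_n$.
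\end{lemma}

\begin{proof}
In this proof, $O(g)$ denotes a coefficient whose $\bn$-derivatives of each order $n$ are bounded by $C_n[\bu]_{n+6}\,g(\zeta)$ on $\zeta>0$. Such bounds follow from \eqref{H}--\eqref{W}, the product and composition estimates in $C^n_b$, and Taylor's formula at the wall. Each division by $\zeta$ costs one derivative.

1. We have $\tr(AM)=\tr(AS)-\bu_z\cdot A\bq$, $\tr A=-w_z$ and $\bu^\perp\cdot\bu_{zz}=m_z$. From $\bR_z=P\bu_z+\bu_z\cdot\nabla\bu+w_z\bu_z$ we also get $\bq\cdot P\bu_z=\bq\cdot\bR_z-\bu_z\cdot A\bq-w_zb_z$. The terms $\bu_z\cdot A\bq$ cancel in $\tr(H-Q)$, and we are left with
\begin{equation}\label{K}
\begin{split}
mK={}&2m_z\gamma+2\tr(AS)-\bq\cdot\bR_z+w_zb_z-w_{zz}b\\
&+\nabla w\cdot\ba_z-\ba\cdot\nabla w_z-\nabla\cdot\bff .
\end{split}
\end{equation}
We multiply this by $\delta e^{-\zeta}/m=O(\varpi^{-2})$. For the first three terms we use
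\[
\frac{2\delta m_z}m=\frac4\zeta+O(1),\quad
\frac{2\delta e^{-\zeta}A}m=\frac{4\nabla\tau}{m_0\zeta}+O(1),\quad
\frac{\delta\bR_z}m=\frac{2\bR_{zz}|_{z=0}}{m_0\zeta}+O(1).
\]
By \eqref{qb}, up to a term that satisfies the bound for $\cK_1$, they contribute
\[
\frac4\zeta\Big(G+\ell(S)-\frac{\mu\kappa}{2m_0}s\Big)=\frac4\zeta\big(G+\ell(S)-\mu G(0)\big).
\]
This equals \eqref{K0} by \eqref{ell}.

For the other terms we use
\[
w_z,\ \nabla w_z=O(\varpi),\qquad w_{zz}=O\big((1+\zeta)e^{-\zeta}\big),\qquad\nabla w=O\big((1+\zeta)\varpi^2\big).
\]
The terms with $b$ become $O(\varpi^{-1})b_z+O(\zeta^{-2})b$, and go into $\cK_1$ by \eqref{qb}. The terms with $\ba$ become $\cK_2=O(1)\bh_\zeta+O(\varpi^{-1})\bh$, which is bounded by Hardy's inequality. The last term defines $\cK_f$. It satisfies the stated bound because $\bff$ vanishes to second order at the wall.

2. For a constant $c$ we have $\delta^2e^{-c\zeta}P(e^{c\zeta}f)=P_0f+O(1)f_\zeta+O(1)f$. Thus $\eqref{ext}_1$ and $\eqref{ext}_3$ become
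\begin{align*}
P_0\bh&=O(1)\bh_\zeta+O(1)\bh+O(\zeta^{-2})b+\delta^2e^{\zeta/2}\bff,\\
P_0G&=\cK_\zeta+\cK+O(1)G_\zeta+O(1)G,
\end{align*}
with the boundary condition in \eqref{sys}. Next, $\bu_z$, $\bu_{zz}$ and $P\bu_z$ are $O(e^{-\zeta})$, while $A,\nabla A=O(1)$ and $A_z=O((1+\zeta)e^{-\zeta})$. So $\eqref{ext}_2$ expresses $P_0S-\delta^2\nabla\bff$ as a combination of
\[
\cK,\quad S,\quad S_\zeta,\quad G,\quad\hat\bq,\quad b/\zeta^2,\quad\bh,\quad\bh_\zeta
\]
with coefficients $O(1)$. Finally,
\[
P_0T=P_0S-\lambda^{-1}\Pi\,P_0G-\delta^2G\,\bu\cdot\nabla(\Pi/\lambda).
\]
This proves \eqref{sys} and \eqref{K1}.

3. Each operator above is a finite sum of compositions of multiplications by coefficients and of bounded operators independent of $(x,y)$. The $C^n(\Gamma)$ bounds follow from the Leibniz rule and interpolation.
\end{proof}

We test \eqref{sys} with $Z'\in\cV$, using the inner product
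\[
\langle Z,Z'\rangle_*=\Lambda\,\bh\cdot\bh'+\eta\,T:T'+64\,\ell(T)\ell(T')+GG' .
\]
It does not depend on $\zeta$, and the constants $\Lambda,\eta>0$ will be chosen below. Since $\bh'$ and $T'$ vanish at the wall, integration by parts produces only the boundary term $(G_\zeta+\cK)(0)\,G'(0)$. Hence \eqref{sys} is equivalent to \eqref{weak}, where $(u_1,u_2)=(u,v)$ and
\begin{align*}
\mathsf m_i(Z,Z')&=\delta^2\int u_i\langle Z,Z'\rangle_*\,d\zeta+\frac{\delta\tau_i}\lambda G(0)G'(0),\\
\mathsf a(Z,Z')&=\int\big\langle Z_\zeta+\bd\,(\cK_0+\cK_1+\cK_2),Z'_\zeta\big\rangle_*d\zeta-\int\langle\cF_1,Z'\rangle_*d\zeta-\beta G(0)G'(0),\\
\mathsf g(Z')&=\int\langle\cF_f,Z'\rangle_*d\zeta-\int\cK_f\langle\bd,Z'_\zeta\rangle_*d\zeta .
\end{align*}

\begin{lemma}[Energy estimate]\label{coer}
For suitable $\eta$ and $\Lambda$, these forms satisfy the hypotheses of Lemma \ref{abs}, with $\Theta_n\le C_n[\bu]_{n+6}$ and $\|\mathsf g\|_{C^n}\le C_nY_n$.
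\end{lemma}

\begin{proof}
The upper bounds follow from Lemma \ref{struct} and from $\bu|_{z=0}=0$. The lower bound for $\mathsf m_1$ holds because $u\ge c_0\varpi$ and $\lambda>0$. It remains to bound $\mathsf a(Z,Z)$ from below.

1. Let $\theta=\ell(T)$, $X_1=\|\theta_\zeta\|$ and $X_2=\|G_\zeta\|$. By \eqref{ell},
\[
\langle\bd,Z_\zeta\rangle_*=64(1-\mu)\theta_\zeta+G_\zeta-\eta\lambda^{-1}\Pi:T_\zeta .
\]
Since $\theta(0)=0$, we have $\int4\zeta^{-1}\theta\theta_\zeta\,d\zeta=2\|\theta/\zeta\|^2\ge0$. Together with Hardy's inequality, this gives
\[
\int\cK_0\theta_\zeta\,d\zeta\ge-8|\mu|X_1X_2,\qquad\|\cK_0\|\le8X_1+8|\mu|X_2 .
\]
Using $|\mu|\le10^{-3}$, we deduce
\begin{align*}
64X_1^2+X_2^2+\int\cK_0\big(64(1-\mu)\theta_\zeta+G_\zeta\big)d\zeta
&\ge64X_1^2+0.99X_2^2-9X_1X_2\\
&\ge\tfrac12(X_1^2+X_2^2).
\end{align*}

2. The corresponding terms with the factor $\eta$ satisfy
\[
\eta\|T_\zeta\|^2-\frac\eta\lambda\int\cK_0\,\Pi:T_\zeta\,d\zeta\ge\frac\eta2\|T_\zeta\|^2-C\eta(X_1^2+X_2^2).
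\]
Fix $\eta$ with $C\eta\le\frac14$. The term with $\cK_2$ is at most $C\|\bh\|_{H^1}(\|T_\zeta\|+X_2)$, where $C$ does not depend on $\Lambda$. For large $\Lambda$, its part involving $\|\bh_\zeta\|$ is absorbed by $\Lambda\|\bh_\zeta\|^2$ and the positive terms above. By \eqref{K1}, we arrive at
\[
\mathsf a(Z,Z)\ge c\|Z_\zeta\|^2-C\big(\|Z\|+|G(0)|\big)\|Z\|_\cV .
\]
Now \eqref{low} and Young's inequality give the required bound.
\end{proof}

\subsection{Conclusion}\label{secconc}
\begin{proof}[Proof of Proposition \ref{lin}]
1. The operator $\cL_\bu$ maps $\cX_\infty$ into $\cY_\infty$. It is injective by Lemmas \ref{equiv}(ii), \ref{coer} and \ref{abs}. Given $\bff\in\cY_\infty$, Lemmas \ref{coer} and \ref{abs} provide a flat solution of \eqref{ext} with $\|Z\|_{C^n(\Gamma;\cV)}\le CY_{n+2}$. By Lemma \ref{equiv}(i), $\ba=e^{-\zeta/2}\bh$ solves $\cL_\bu\ba=\bff$.

2. We recover the decay $e^{-\zeta}$. Write the equation as
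\[
P\ba+\ba\cdot\bn\bu=\bff':=\bff-W[\ba]\bu_\zeta .
\]
Step 1 and \eqref{Y} give $|\bn^nW[\ba]|\le CY_{n+3}$ and $|\bn^n\bff'|\le CY_{n+3}e^{-\zeta}$.

For $t\ge0$, let $\phi_t=e^\zeta/\cosh(\zeta-t)$. Each $\phi_t$ is bounded. The ratios $\phi_t'/\phi_t$ and $\phi_t''/\phi_t$, and the norm $\|e^{-\zeta}\phi_t\|$, are bounded uniformly in $t$. So $\phi_t\ba\in C^\infty(\Gamma;H^1_0)$ solves a problem \eqref{dir} with right side $\delta^2\phi_t\bff'$ and with bounds independent of $t$. Lemma \ref{abs} and \eqref{Y} give $\|\phi_t\ba\|_{C^n(\Gamma;H^1)}\le CY_{n+5}$. The equation then gives $\|\phi_t\ba\|_{C^n(\Gamma;H^2)}\le CY_{n+6}$. Evaluating at $\zeta=t$, we find
\[
|\bn^n\ba|+|\bn^n\ba_\zeta|\le CY_{n+6}\,e^{-\zeta}.
\]

3. The remaining normal derivatives come from $\ba_{\zeta\zeta}=\delta^2(\cB(\bu,\ba)+\cB(\ba,\bu)-\bff)$. This identity and Step 2 yield
\[
|\ba|_{n+2}\le CY_{n+8}+C\sum_{j=0}^n[\bu]_{j+1}|\ba|_{n+1-j}.
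\]
By induction and \eqref{Y}, $|\ba|_n\le C_nY_{n+6}$, which implies \eqref{tame}. The same identity shows that $\ba_{zz}=\ba_{zzz}=0$ at the wall. Thus $\ba\in\cX_\infty$.
\end{proof}

\section{Existence of the Three-Dimensional Prandtl Layer}\label{sec3}
\subsection{Compatibility conditions}\label{seccomp}
In this section $\pa_x$ is taken at fixed $\zeta$. Put $\bu_*=(1-\chi(\zeta))\bU$. Given $\bu_0$ vanishing at the wall, we look for a formal solution
\[
\bu\sim\bu_*+\sum_{j\ge0}\frac{x^j}{j!}\bv_j(y,\zeta),\qquad\bv_j|_{\zeta=0}=0,\qquad\bv_0=\bu_0-\bu_*|_{x=0}.
\]
The equation $\pa_x^j\cR(\bu)|_{x=0}=0$ has the form
\begin{equation}\label{rec}
u_0\bv_{j+1}-\Big(\int_0^\zeta(\bv_{j+1})_1\,d\zeta'\Big)\pa_\zeta\bu_0=\bF_j ,
\end{equation}
where $\bF_j$ involves only $\bv_0,\dots,\bv_j$ and at most two of their derivatives. The left side is $O(\zeta^2)$, so we need
\begin{equation}\label{comp}
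\bF_j=\pa_\zeta\bF_j=0\quad\text{on }\zeta=0 .
\end{equation}
If $u_0\ge c\varpi$ and \eqref{comp} holds, then \eqref{rec} is solved by
\[
\bv_{j+1}=\frac{\bF_j}{u_0}+\pa_\zeta\bu_0\int_0^\zeta\frac{(\bF_j)_1}{u_0^2}\,d\zeta' .
\]
This is the only solution that vanishes at the wall, since the homogeneous solutions are $c(y)\pa_\zeta\bu_0$.

We say that $\bu_0$ is \emph{compatible of order $J$} if it vanishes at the wall and \eqref{comp} holds for $0\le j<J$. Each step costs at most four derivatives and preserves the decay $e^{-\zeta}$. Hence the norms $|\bv_j|_J$, $j\le J$, are bounded in terms of $c_0$ and $[\bu_0]_{5J}$. In these norms, the $\bv_j$ are Lipschitz functions of compatible data on bounded sets.

\begin{remark}[Construction of data]\label{data}
Suppose that $\bU\wedge\nabla p>0$ on $x=0$. An example is the swept flow $\bU=(U(x),V)$ with $U'>0$ and a constant $V>0$.

For any smooth $\tau(x,y)$, the equation $\bu_{zz}=\cB(\bu,\bu)+\nabla p$ determines recursively a formal series $\tau z+\frac12\nabla p\,z^2+\cdots$. Let $\bu_0$ have this series, taken at $x=0$, as its Taylor series at the wall. By induction, the Taylor series of each $\bv_j$ is the corresponding derivative of the formal solution. So $\bu_0$ is compatible of every order.

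Choose $\tau=(1,k)$ with $k=V/U-\e$ and $k_x+kk_y<0$ on $x=0$. For small $\e>0$ we have $\tau\wedge\nabla p>0$, and \eqref{W} holds. Realize the series near the wall by Borel's lemma. Continue $u_0$ as a positive function equal to $U$ for large $z$. Continue $v_0/u_0$ as a function with positive $z$-derivative, equal to $V/U-e^{-\zeta}$ for large $z$. Then \eqref{H} holds as well. Apart from these requirements, both continuations are arbitrary smooth functions of $(y,z)$.
\end{remark}

Suppose that $\tilde\bu$ vanishes at the wall, that $[\tilde\bu]_J<\infty$, and that $\pa_x^j(\tilde\bu-\bu_*)|_{x=0}=\bv_j$ for $j\le J$. We correct it by setting
\begin{equation}\label{corr}
\bar\bu=\tilde\bu+\chi(\zeta)\Big(\frac{z^2}2\,\cR(\tilde\bu)|_{z=0}+\frac{z^3}6\,\pa_z\cR(\tilde\bu)|_{z=0}\Big).
\end{equation}
The derivatives of the correction of order at most $J-3$ vanish at $x=0$. At the wall, $\bar\bu=0$, $\bar\bu_{zz}=\nabla p$ and $\bar\bu_{zzz}=0$. Consequently,
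\begin{equation}\label{app}
\bar\bu|_{x=0}=\bu_0,\qquad[\bar\bu]_{J-3}<\infty,\qquad\cR(\bar\bu)\in\cY_{J-5}.
\end{equation}

\subsection{The Nash--Moser iteration}
We use H\"ormander's scheme \cite{Ho}, with dyadic steps as in \cite{BH}. The argument is short because $\cR$ is quadratic, so we give it in full.

\begin{lemma}\label{smooth}
Let $I\subset\{0,1,2,3\}$, and consider functions with $\pa_\zeta^if|_{\zeta=0}=0$ for $i\in I$. There are linear operators $\cS_j$, $j\ge0$, which preserve these conditions and satisfy, for $N\ge3$,
\begin{equation}\label{S}
|\cS_jf|_n\le C2^{j(n-N)_+}|f|_N\quad(n\ge0),\qquad|f-\cS_jf|_n\le C2^{j(n-N)}|f|_N\quad(n\le N).
\end{equation}
For functions whose derivatives of order at most $N$ vanish at $x=0$, there are such operators for which $\cS_jf$ is also flat.
\end{lemma}

\begin{proof}
Let $\theta=2^j$. Extend $e^\zeta f$ across the boundary by an operator that is bounded on every $C^n_b$. Convolve at scale $\theta^{-1}$ with a Schwartz kernel whose Fourier transform equals $1$ near the origin, and multiply by $e^{-\zeta}$. The result $f_\theta$ satisfies \eqref{S}.

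For $i\in I$, the trace $t_i=\pa_\zeta^if_\theta|_{\zeta=0}$ satisfies $\|t_i\|_{C^n}\le C\theta^{n+i-N}|f|_N$ for all $n$. This follows from the second estimate if $n+i\le N$, and from the first otherwise. Hence $f_\theta'=f_\theta-\sum_{i\in I}\chi(\theta\zeta)\zeta^it_i/i!$ satisfies \eqref{S} and the wall conditions.

If $f$ vanishes to order $N$ at $x=0$, then Taylor's formula and \eqref{S} bound the derivatives of order $n$ of $e^\zeta f'_\theta$ by $C\theta^{n-N}|f|_N$ on $x\le2/\theta$. In this case we use $(1-\chi(\theta x))f'_\theta$.
\end{proof}

It follows from \eqref{S} that $|(\cS_j-\cS_{j-1})f|_n\le C2^{j(n-N)}|f|_N$ for all $n$. On $\cX_N$ and $\cY_N$ we use the flat version with the corresponding set $I$. A background $\bu$ is approximated by
\begin{equation}\label{bk}
\bu^{(k)}=\bu_*+\cS_k(\bu-\bu_*),\qquad I=\{0,3\}.
\end{equation}

\begin{proposition}\label{NM}
Let $29\le N_*\le\infty$. Let $\bar\bu$ be admissible, with $|\mu|\le\frac12\cdot10^{-3}$ and $[\bar\bu]_{N_*+14}<\infty$. There is $\e_0>0$, depending only on $c_0$, $L$ and $[\bar\bu]_{43}$, with the following property. For each $\bff\in\cY_{N_*}$ with $|\bff|_{29}\le\e_0$, there is $\ba\in\cX_{N_*-15}$ such that
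\[
\cR(\bar\bu+\ba)=\cR(\bar\bu)+\bff,\qquad|\ba|_{N-15}\le C_N|\bff|_N
\]
for all integers $29\le N\le N_*$. Here $C_N$ depends on $\bar\bu$ only through $c_0$ and $[\bar\bu]_{N+14}$.
\end{proposition}

\begin{proof}
1. Assume first that $[\bar\bu]_\infty<\infty$. Start from $\bb_0=0$, $\bff_0=\bff$ and $\bg_0=\cS_0\bff$. For $j\ge0$ define
\begin{gather*}
\ba_j=\cL^{-1}_{\bar\bu+\cS_j\bb_j}\bg_j,\qquad\bc_j=\bb_j-\cS_j\bb_j,\\
\be_j=\cB(\bc_j,\ba_j)+\cB(\ba_j,\bc_j)+\cB(\ba_j,\ba_j),\\
\bb_{j+1}=\bb_j+\ba_j,\qquad\bff_{j+1}=\bff_j-\be_j,\qquad\bg_{j+1}=\cS_{j+1}\bff_{j+1}-\cS_j\bff_j .
\end{gather*}
As long as the backgrounds are admissible, we have $\ba_j\in\cX_\infty$ and $\bg_j,\be_j\in\cY_\infty$. Moreover $\cR(\bar\bu+\bb_{j+1})-\cR(\bar\bu+\bb_j)=\bg_j+\be_j$, so that
\begin{equation}\label{tel}
\cR(\bar\bu+\bb_{j+1})-\cR(\bar\bu)=\bff+(\cS_j\bff_j-\bff_j)+\be_j .
\end{equation}

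2. Note that $29=2r+3$. Let $\e=|\bff|_{29}$ and
\[
E_j^N=\max_{3\le n\le N}2^{j(N-n)}|\be_j|_n,\qquad\Sigma_j^N=|\bff|_N+\sum_{i<j}E_i^N .
\]
We show by induction that $\Sigma_j^{29}\le3\e$ and that
\begin{equation}\label{ind}
|\ba_j|_n\le C_N\Sigma_j^N2^{j(n+r-N)},\qquad0\le n\le N+1 .
\end{equation}
Assume that $\Sigma^{29}_j\le3\e$ and that \eqref{ind} holds for all smaller indices. Then $|\cS_j\bb_j|_r\le C\e$. So for small $\e_0$, the background $\bar\bu+\cS_j\bb_j$ is admissible with constant $c_0/2$, and $[\bar\bu+\cS_j\bb_j]_{n+r}\le C_N2^{jn}$ for $n\le N+1$.

For $j\ge1$ we have $\bg_j=(\cS_j-\cS_{j-1})\bff_{j-1}-\cS_j\be_{j-1}$ and $|\bff_{j-1}|_N\le\Sigma_j^N$. Hence $|\bg_j|_n\le C\Sigma_j^N2^{j(n-N)}$ for $n\ge3$, and this is also true for $j=0$. Now \eqref{tame} gives \eqref{ind}, with a constant independent of $j$.

Summing \eqref{ind} over the smaller indices yields $|\bb_j|_{N+1}\le C_N\Sigma_j^N2^{j(r+1)}$. By \eqref{S}, $\bc_j$ therefore obeys a bound of the form \eqref{ind}. We apply \eqref{B} to $\be_j$, and estimate the factors $|\cdot|_1$ with $N=29$. This gives
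\begin{equation}\label{E}
E_j^N\le C_N\,\Sigma_j^N2^{j(r+1)}\cdot\e\,2^{j(r+1-29)}=C_N\,\e\,2^{-j}\,\Sigma_j^N .
\end{equation}
If $3C_{29}\e_0\le1$, then $E_i^{29}\le2^{-i}\e$ for $i\le j$. Hence $\Sigma_{j+1}^{29}\le3\e$, which closes the induction.

3. By \eqref{E}, $\Sigma^N_{j+1}\le(1+C_N\e2^{-j})\Sigma_j^N$. Thus $\Sigma_j^N\le C_N|\bff|_N$ for all $j$. By \eqref{ind}, the series $\ba=\sum\ba_j$ converges in $|\cdot|_{N-14}$, with norm at most $C_N|\bff|_N$. Letting $j\to\infty$ in \eqref{tel} gives the equation.

For general $\bar\bu$, we apply this result to $\bar\bu^{(k)}$ from \eqref{bk}, with $k$ large. The bounds are uniform in $k$. We pass to a limit by the Arzel\`a--Ascoli theorem, at the cost of one derivative.
\end{proof}

\subsection{Proofs of Theorems \ref{thm1} and \ref{thm2}}
\begin{proof}[Proof of Theorem \ref{thm1}]
{\it Step 1. Existence.} Let
\[
\tilde\bu=\bu_*+\sum_{j\le52}\frac{x^j}{j!}\bv_j+\sum_{52<j\le J}\chi\Big(\frac x{t_j}\Big)\frac{x^j}{j!}\bv_j ,
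\]
where $t_j>0$ is so small that the $j$-th term has norm $|\cdot|_{j-1}$ at most $2^{-j}$. Define $\bar\bu$ by \eqref{corr}. Then \eqref{app} holds, and $[\bar\bu]_{49}$ is bounded in terms of $c_0$ and $[\bu_0]_{260}$.

At $x=0$, the field $\bar\bu$ satisfies \eqref{H}--\eqref{W}, and $\mu=0$. So there is $L_1>0$, depending only on the same quantities, such that $\bar\bu$ is admissible on $\Omega_{L_1}$, with constant $c_0/2$ and $|\mu|\le\frac12\cdot10^{-3}$.

On $\Omega_{L_1}$, put $\bff=-\chi(x/L)\cR(\bar\bu)$. Taylor's formula at $x=0$ gives $|\bff|_{29}\le CL|\cR(\bar\bu)|_{30}$, with $C$ independent of $L\le\min(1,L_1)$. For small $L$ we can thus apply Proposition \ref{NM} on $\Omega_{L_1}$, with $N_*=n+15$. The field $\bu=\bar\bu+\ba$ satisfies $[\bu]_n<\infty$ and solves \eqref{P} for $x\le L$. Since $|\ba|_{14}\le CL$, it satisfies \eqref{H}--\eqref{W} with $c_0/4$ if $L$ is small.

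\smallskip
{\it Step 2. Uniqueness.} Let $\bu'$ be another solution with the same data and $[\bu']_{20}<\infty$. Put $\ba=\bu'-\bu$ and $\check\bu=\frac12(\bu+\bu')$. Since $\cR$ is quadratic, $\cL_{\check\bu}\ba=0$. The uniqueness in \eqref{rec} and the equation at the wall show that $\ba\in\cX_{19}$.

Let $x_*$ be the largest number such that $\ba=0$ for $x\le x_*$, and suppose that $x_*<L$. On $x\le x_*$ we have $\check\bu=\bu$ and $\mu=0$. By continuity, $\check\bu$ is admissible with $|\mu|\le\frac12\cdot10^{-3}$ on $\Omega_{L'}$ for some $L'>x_*$. On that domain, \eqref{tame} gives for large $k$
\[
|\cS_k\ba|_0\le C\,|\cL_{\check\bu^{(k)}}\cS_k\ba|_{13}.
\]
The right side tends to $C|\cL_{\check\bu}\ba|_{13}=0$. So $\ba=0$ on $\Omega_{L'}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\e=|\bu_0-\hat\bu_0|_{5J}$. Let $\bv_j$ and $\hat\bv_j$ be the coefficients determined by the two data. Put
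\[
\tilde\bu=\hat\bu+\sum_{j\le J}\frac{x^j}{j!}(\bv_j-\hat\bv_j),
\]
and define $\bar\bu$ by \eqref{corr}. Since $\cR(\hat\bu)=0$, we have \eqref{app} together with $|\bar\bu-\hat\bu|_{J-3}+|\cR(\bar\bu)|_{J-5}\le C\e$. For small $\e$, Proposition \ref{NM} therefore applies on all of $\Omega_L$, with $\bff=-\cR(\bar\bu)$ and $N_*=n+15$. It gives a solution with $|\bu-\hat\bu|_n\le C\e$. This solution is admissible, so Step 2 above proves its uniqueness.
\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{sec4}
We construct growing approximate solutions to every order, in the manner of Lax \cite{Lax}. The perturbations are complex, and we take real parts at the end.

\smallskip
\noindent{\it Step 1. The ansatz.} Since $\cR(\bu)=0$, we have $\mu=0$, and \eqref{ell} reads $\tau\wedge(\tau\cdot\nabla\tau)=-\lambda m_0$. Near $(L,y_0)$, let $\psi$ solve $\tau\cdot\nabla\psi=0$ with $\psi(L,y)=y-y_0$. Then $\nabla\psi=\varrho\tau^\perp$ with $\varrho>0$. We work in a small set $\{L-2l\le x\le L,\ |\psi|\le l\}$ on which $\tau_1>0$, $m_0>0$ and $\lambda<0$. Put
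\[
\xi=z/\e,\qquad\alpha=\varrho m_0/2>0,\qquad\cP=-\pa_\xi^2+i\alpha\xi^2 .
\]
The Dirichlet problem for $\cP$ is uniquely solvable in the Schwartz class on $\xi\ge0$. Indeed, the form of $e^{-i\pi/4}\cP$ is coercive, and decay follows from energy estimates with polynomial weights. By scaling, the solution depends smoothly on $\alpha$.

Let $\cP D=0$ with $D(0)=1$. Testing with $\bar D$ gives $\operatorname{Re}D_\xi(0)=-\int|D_\xi|^2d\xi<0$. Define $\sigma$ and $\phi$ by
\[
\tau\cdot\nabla\phi=\sigma:=\lambda D_\xi(0),\qquad\phi|_{x=L}=0 .
\]
Then $\operatorname{Re}\sigma>0$, and so $\operatorname{Re}\phi\le-c(L-x)$. We set $\mathcal E=\exp(i\e^{-4}\psi+\e^{-1}\phi)$ and
\[
\ba'=\mathcal E\big(\sA\tau+\e^3\sB|\tau|^{-2}\tau^\perp\big),\qquad b'=\mathcal E\sC ,
\]
where $X=(\sA,\sB,\sC)$ is a function of $(x,y,\xi)$ that is Schwartz in $\xi$.

Let $\mathbf r=P\ba'+\ba'\cdot\nabla\bu+b'\bu_z$. Taylor expansion of $\bu$ at the wall gives
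\[
\mathcal E^{-1}\Big(\e^2|\tau|^{-2}\tau\cdot\mathbf r,\ \ \e^{-1}\tau^\perp\cdot\mathbf r,\ \ \e(\nabla\cdot\ba'+b'_z)\Big)\sim\sum_{j\ge0}\e^j\cM_jX ,
\]
where the $\cM_j$ are differential operators with coefficients polynomial in $\xi$. Using $\bu\cdot\nabla\psi=\alpha z^2+O(z^4)$ and $\tau\wedge\bu_z=m_0z+O(z^3)$, we find
\[
\cM_0X=\big(\cP\sA,\ \ \cP\sB+m_0\xi(\sC-2\lambda\sA),\ \ \sigma\sA+i\varrho\sB+\sC_\xi\big).
\]
The only tangential derivative of $X$ that occurs in $\cM_1X$ is the term $(0,0,\tau\cdot\nabla\sA)$.

\smallskip
\noindent{\it Step 2. The leading operator.} We claim that, for Schwartz $F$ and $a\in\mathbb C$, the problem
\[
\cM_0X=F,\qquad\sA(0)=a,\qquad\sC(0)=0
\]
has a unique Schwartz solution. The first equation determines $\sA$, and the third expresses $\sB$ through $\sA$ and $\sC$. The second then becomes
\[
\cP\sC_\xi-2i\alpha\xi\sC=F':=-4i\alpha\lambda\xi\sA+\cP F_3-i\varrho F_2-\sigma F_1 .
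\]
For $\mathsf N=\xi\sC_\xi-2\sC$, this is the Dirichlet problem $\cP\mathsf N=\xi F'$, $\mathsf N(0)=0$. Its solution has $\mathsf N_{\xi\xi}(0)=0$. Therefore
\[
\sC=-\xi^2\int_\xi^\infty t^{-3}\mathsf N(t)\,dt
\]
is smooth up to $\xi=0$ and vanishes there. This proves the claim.

Let $X^0$ be the solution for $F=0$ and $a=1$. Then $\sA=D$. Since $\cP(\xi D_\xi)=-4i\alpha\xi^2D$, we get $\mathsf N=\lambda\xi D_\xi$. Hence $\sC_\xi(0)=-\lambda D_\xi(0)=-\sigma$, and the third equation gives $\sB(0)=0$.

For general $F$ and $a$, it follows that $\sB(0)=\mathfrak b(F)$ for a linear functional $\mathfrak b$ that does not involve $a$. Moreover $\cM_0(0,D/(i\varrho),0)=(0,0,D)$, so that $\mathfrak b(0,0,D)=1/(i\varrho)$.

\smallskip
\noindent{\it Step 3. Higher orders.} We solve $\sum_{i=0}^j\cM_iX_{j-i}=0$ successively, with $\sA_j(0)=a_j$ and $\sC_j(0)=0$. By Step 2, $X_j-a_jX^0$ is determined by $a_0,\dots,a_{j-1}$, and $\sB_0(0)=0$. The condition $\sB_{j+1}(0)=0$ is the transport equation
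\[
(i\varrho)^{-1}\tau\cdot\nabla a_j+\mathfrak b(\cM_1X^0)\,a_j=\text{terms determined by }a_0,\dots,a_{j-1}.
\]
We solve it from $x=L$, with $a_0=\chi(4|y-y_0|/l)$ there, and with $a_j=0$ there for $j\ge1$. Then every $X_j$ is supported in $|\psi|\le l/2$ and satisfies $\sB_j(0)=\sC_j(0)=0$.

\smallskip
\noindent{\it Step 4. Conclusion.} Fix $n$, and take $X=\sum_{j\le k}\e^jX_j$ with $k=4n+14$. Multiply $(\ba',b')$ by $\chi(z)\chi((L-x)/l)$, and keep the same notation. The resulting errors are $O(\e^\infty)$, because $X$ is Schwartz and $\operatorname{Re}\phi\le-c(L-x)$. Since $b'|_{z=0}=0$,
\[
\bff:=\cL_\bu\ba'=\mathbf r-\bu_z\int_0^z(\nabla\cdot\ba'+b'_z)\,dz' .
\]
We have $|\mathcal E|\le1$, and each derivative costs at most $\e^{-4}$. Thus $|\bff|_{n+3}\le C\e^{k-1-4(n+3)}=C\e$.

At the wall, $\ba'=\Phi\tau$ for a function $\Phi(x,y)$ with $\Phi(L,y_0)=1$. We remove this trace with the infinitesimal form of Prandtl's transposition symmetry. Namely, $w[\Phi\bu_z]=\Phi w_z-\bu\cdot\nabla\Phi$, and therefore $\cL_\bu(\Phi\bu_z)=\Phi\,\pa_z\cR(\bu)=0$. Set
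\[
\ba^\e=\ba'-\Phi\bu_z+\chi(\zeta)\Big(\frac{z^2}2\bff|_{z=0}+\frac{z^3}6\bff_z|_{z=0}\Big).
\]
As in \eqref{corr}, the last term makes $\ba^\e_{zz}$ and $\ba^\e_{zzz}$ vanish at the wall. So $\operatorname{Re}\ba^\e\in\cX_\infty$ and $|\cL_\bu\operatorname{Re}\ba^\e|_n\le C\e$. On the other hand, for a fixed small $z_0>0$,
\[
\ba^\e(L,y_0,z_0)\to-\bu_z(L,y_0,z_0)\ne0\qquad\text{as }\e\to0 .
\]
No estimate $|\ba|_0\le C|\cL_\bu\ba|_n$ can therefore hold on $\cX_\infty$. \qed

\begin{remark}\label{rev}
The hypotheses of Theorem \ref{thm3} can hold together with \eqref{H}. Take the swept flow of Remark \ref{data}, $\delta=1/U$, and smooth data independent of $y$. By uniqueness, the solution $(u,v)$ of Theorem \ref{thm1} is independent of $y$. Then $(u,v+v')$ is also a solution whenever $v'(x,z)$ solves $Pv'=0$ and vanishes at the wall and at infinity.

The formal series in $z$ for $v'$ with $v'_z|_{z=0}=kx$ starts with $k\tau_1z^4/12$ at $x=0$. Take $k$ large, and choose $v'|_{x=0}$ with this Taylor series, supported very near the wall. This reverses \eqref{W} and preserves \eqref{H}. After subtracting a Borel sum of its Taylor series in $x$, we obtain $v'$ from \eqref{dir}, and Steps 2 and 3 of Section \ref{secconc} give $|v'|_\infty<\infty$. It remains to take $L$ small.
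\end{remark}

\end{document}
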